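\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ax}{\la x\ra}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\U}{\mathcal U}
\newcommand{\pp}{{p\to p}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[$L^p$-boundedness of short-range wave operators]
{The $L^p$-boundedness of wave operators for general short-range perturbations of the Laplacian}
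\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 47A40; Secondary 35P25, 81U05}
\keywords{Wave operators, $L^p$-boundedness, short-range perturbations}

\begin{abstract}
Let $d\ge2$ and $|V(x)|\le C\ax^{-\delta}$ with $1<\delta\le 2$. We prove that the wave operators for $-\Delta+V$ on $\R^d$, restricted to energies away from zero, are bounded in $L^p$ if $|1/2-1/p|<(\delta-1)/(d-1)$, and for all $1\le p\le\infty$ if $V$ has $d/2$ derivatives of symbol type. We find the range of $p$ for each decay rate and each degree of smoothness, and show that it is optimal up to its end points. On compact intervals of positive energy without eigenvalues, the same range holds for short-range perturbations of all coefficients of the Laplacian, with trapping allowed. For $-\dv g\nabla$ it holds down to zero energy.
\end{abstract}

\maketitle

\section{Introduction and theorem}

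Let $H_0=-\Delta$ on $\R^d$, $d\ge2$, and let $H=H_0+V$ with a real potential such that $|V(x)|\le C\ax^{-\delta}$. If $\delta>1$, the wave operators
\[
W_\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist as strong limits and are complete, and the positive spectrum of $H$ is purely absolutely continuous (\cite{Ag,Ka}). For the Coulomb potential the limits do not exist. Through the identity
\begin{equation}\label{inter}
F(H)P_{ac}(H)=W_\pm F(H_0)W_\pm^*,
\end{equation}
$L^p$ bounds for $W_\pm$ carry estimates from $H_0$ over to $H$.

The $L^p$ theory begins with Yajima \cite{Y1,Y2} and has been developed for potentials which decay much faster than scattering theory requires. For these the influence of zero energy is now well understood: four dimensional resonances were treated in \cite{Y4}, and end point questions in \cite{CMY}. Sharper conditions on $V$ are listed in \cite{Y4} among the remaining problems.

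Let $\chi_{\le a}(\lam)$ be smooth, equal to $1$ for $\lam\le a$ and to $0$ for $\lam\ge2a$, and let $\chi_{\ge a}=1-\chi_{\le a}$. The standard result away from zero energy is the following. We quote it in the form recorded in \cite{CMY}; the version for $d=4$ in \cite{Y4} has $\delta>7$.

\begin{theorem}[\cite{Y1,Y2,Y3}]\label{old}
Let $d\ge3$, $\delta>d+2$ and $\mathcal F(\ax^{2\tau}V)\in L^{(d-1)/(d-2)}$ for some $\tau>(d-2)/(d-1)$. Then $W_\pm\chi_{\ge a}(|D|)$ are bounded in $L^p$ for $1\le p\le\infty$ and $a>0$.
\end{theorem}

For $d=3$ and regular zero energy, Beceanu and Schlag \cite{BS} need only $\ax^{1+\ep}V\in L^2$, which corresponds to $\delta>5/2$. Potentials homogeneous of degree $-2$ are studied in \cite{MSZ,DGZ}. For $d\ge4$ some smoothness is necessary at high energy (\cite{GV,EGG}).

For deterministic potentials with $1<\delta<2$, the literature known to us concerns $d=1$, where the eigenfunctions solve an ordinary differential equation. There the high energy part is bounded (\cite{DF}). Hoshiya and Taira \cite{HT} have shown that the low energy part can then be unbounded for all $p\ne2$, and that for $V=c\ax^{-\delta}$, $c\ne0$, $0<\delta\le1$, the modified wave operators are unbounded for $p\neq 2$ even at intermediate energies.

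In this paper we extend the $L^p$ theory to the whole range $\delta>1$ in every dimension $d\ge2$, and to perturbations of the principal part. Let $D=-i\nabla$ and
\[
H=H_0+P,\qquad P=\sum_{|\alpha|,|\alpha'|\le1}D^\alpha v_{\alpha\alpha'}(x)D^{\alpha'},\qquad \overline{v_{\alpha\alpha'}}=v_{\alpha'\alpha}\in L^\infty .
\]
We always assume that the second order coefficients are real and that $H$ is uniformly elliptic. We define $H$ by its form on the Sobolev space $H^1$.

\begin{definition}
Let $\delta>1$ and $s\ge0$.

(1) $S(\delta,s)$ is the space of functions $v$ with finite norm
\[
\|v\|_\infty+\sup_{\rho\ge1}\rho^{\delta}\|v(\rho\,\cdot)\|_{C^s(\{1\le|x|\le4\})}.
\]
Here $C^s$ is the H\"older space, and $C^0$ means $L^\infty$.

(2) For $1\le p\le\infty$ put $\gamma=|1/2-1/p|$. We call $p$ \emph{admissible} if
\begin{equation}\label{adm}
(d-1)\gamma<\delta-1+s\qquad\text{and}\qquad d\gamma<2(\delta-1)+s .
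\end{equation}
\end{definition}

Thus $S(\delta,0)$ consists of all measurable $v$ with $|v|\le C\ax^{-\delta}$, and for $s=0$ condition \eqref{adm} reads $\gamma<(\delta-1)/(d-1)$. All $p\in[1,\infty]$ are admissible if $\delta>1$ and $s\ge d/2$, and also if $\delta=2$, $d\ge3$ and $s>(d-3)/2$. Boundedness in $L^p$ means an estimate on $L^2\cap L^p$.

\begin{theorem}\label{main}
Let $d\ge2$, let the coefficients of $P$ belong to $S(\delta,s)$ with $\delta>1$, and let $p$ be admissible.

\noindent{\rm(1)} Let $\chi\in C_0^\infty((0,\infty))$ be such that $\lam^2$ is not an eigenvalue of $H$ for $\lam\in\supp\chi$. Then $W_\pm\chi(|D|)$ are bounded in $L^p$.

\noindent{\rm(2)} Let $H=H_0+V$ with $V\in C^s_{\rm loc}(\R^d)$, and let $\delta\le2$. Then $W_\pm\chi_{\ge a}(|D|)$ are bounded in $L^p$ for every $a>0$.

\noindent{\rm(3)} Let $H=-\dv g\nabla$, that is, let $P$ have second order terms only. Then $W_\pm\chi_{\le a}(|D|)$ are bounded in $L^p$ for small $a>0$, and for every $a$ such that $H$ has no eigenvalue in $(0,4a^2]$.
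\end{theorem}

\begin{theorem}\label{sharp}
Suppose that $(d-1)\gamma>\delta-1+s$ or $d\gamma>2(\delta-1)+s$. Let $\chi\in C_0^\infty((0,\infty))$ equal $1$ near $\lam=1$. Then there is a real $V\in S(\delta,s)\cap C^\infty(\R^d)$ for which $W_\pm\chi(|D|)$ are unbounded in $L^p$.
\end{theorem}

There is no smallness, sign or non-trapping assumption in Theorem \ref{main}. For potentials with symbol-type derivatives, the exponent $d+2$ of Theorem \ref{old} is replaced by $1$, the threshold for the existence of $W_\pm$. We know of no earlier bound of this kind for a perturbed principal part in $d\ge2$. We do not decide the cases of equality in \eqref{adm}, and we make no claim on low energies for potentials or on high energies for metrics.

Since $p$ and $p'$ are admissible together, statement (2), the identity \eqref{inter} and $W_\pm^*W_\pm=1$ give the following.

\begin{corollary}
In the situation of Theorem \ref{main}\,{\rm(2)}, let $p,q$ be admissible and $a>0$. For bounded Borel functions $F$ supported in $[a,\infty)$, the norms of $F(H)$ and $F(H_0)$ from $L^p$ to $L^q$ are comparable, uniformly in $F$.
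\end{corollary}

For instance, $e^{-itH}\chi_{\ge a}(H)$ maps $L^{p'}$ to $L^p$ with norm $O(|t|^{-d\gamma})$ for admissible $p\ge2$. For $d=2$ and $|V|\le C\ax^{-\delta}$, $\delta>5/4$, the Carleson--Sj\"olin theorem \cite{CS} and Lemma \ref{Z} below show that $(1-H)_+^\alpha$ is bounded in $L^4$ for every $\alpha>0$.

We now describe the proof. We cut $P$ into dyadic shells and estimate the change in $W_-$ caused by the shell $|x|\sim2^k$.

In \S2 we collect resolvent estimates. We also show that between shells of very different radii the free resolvent may be replaced by the free spectral density. A Born term then factors into a product of operators, each living at one scale. The outgoing and incoming cut-offs used for this go back to Isozaki and Kitada \cite{IK}.

In \S3 we estimate these operators. As in the classical multiplier theorems, we combine an $L^2$ bound for the rows of the kernel with a bound for the volume on which they are concentrated. For a single scattering the $L^2$ bound is improved by the energy flux through light cones. This gives the sharp exponents.

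In \S4 we treat large perturbations, whose Born series diverges. We use a finite expansion in which the inner part of $P$ is kept unexpanded and is estimated crudely. In a term with $n$ explicit shells, the inner part is cut at radius $2^{\kappa k/n}$. Its total cost is then $2^{O(\kappa k)}$ for every $n$, and the expansion can be stopped because $\sum1/n$ diverges. Statements (2) and (3) follow by scaling in \S5, and Theorem \ref{sharp} is proved in \S6.

\section{Preliminaries, resolvents of truncated operators}

Complex conjugation exchanges $W_+$ and $W_-$ and preserves our class of operators, so we consider only $W=W_-$. The letter $N$ denotes an arbitrarily large number. We put $H^m_\sigma=\ax^{-\sigma}H^m$ and fix $\sigma$ with $1/2<\sigma<\min(1,\delta/2)$. Let $B_\rho=\{|x|<\rho\}$. Fix a radial $\phi\in C_0^\infty(B_1)$ with $0\le\phi\le1$ and $\phi=1$ on $B_{1/2}$, and put $\phi_\rho=\phi(\cdot/\rho)$. The size of $P$ will be measured by
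\[
\mu=\mu(P)=\sum\|v_{\alpha\alpha'}\|_{L^{2d}}.
\]

Let $I\subset(0,\infty)$ be a compact interval and $I^2=\{\lam^2:\lam\in I\}$. Let $\chi$ be smooth and supported in the interior of $I$, and let $\beta\in C_0^\infty((0,\infty))$ be real and equal to $1$ near $I$. We write $\chi,\beta$ also for $\chi(|D|),\beta(|D|)$. Put
\[
R(\zeta)=(H-\zeta)^{-1},\quad R_0(\zeta)=(H_0-\zeta)^{-1},\quad G=G(\lam)=R_0(\lam^2+i0),
\]
and let $E(\lam)=(2\pi)^{-1}\int_\R e^{it(\lam-|D|)}dt$ be the spectral density of $|D|$.

We recall some facts about $H_0$. By stationary phase, the radial kernel $J_t(x)$ of $\beta e^{-it|D|}$ satisfies, with $r=|x|$,
\begin{equation}\label{J}
\begin{aligned}
|\pa_x^\alpha J_t(x)|&\les\la t\ra^{-\frac{d-1}2}\la r-|t|\ra^{-N},\\
|(\pa_t+\pa_r)J_t(x)|&\les\la t\ra^{-\frac{d+1}2}\la r-t\ra^{-N}\qquad(t\ge0).
\end{aligned}
\end{equation}
Powers of $\la t\ra$ and $\la r\ra$ are interchangeable in these bounds. For $\re\zeta\in I^2$ and $0\le\im\zeta\le1$, the operator $R_0(\zeta):H^{-1}_\tau\to H^1_{-\tau}$ is norm continuous if $\tau>1/2$. Moreover, for $\rho,\rho'\ge1$,
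\begin{gather}
\|\phi_\rho R_0\phi_{\rho'}\|_{H^{-1}\to H^1}\les(\rho\rho')^{1/2},\qquad
\|\phi_\rho(\pa_\zeta^nR_0)\phi_\rho\|_{H^{-1}\to H^1}\les\rho^{n+d},\label{free}\\
\int_\R\|\beta e^{it|D|}f\|_{H^1(B_\rho)}^2dt\les\rho\|f\|_2^2.\label{led}
\end{gather}
See \cite{Ag,AH}; the second bound in \eqref{free} is read off from the kernel of $R_0$.

If $\hat f\in C_0^\infty(\R^d\setminus0)$, then $\|Pe^{-itH_0}f\|_{H^{-1}}\les\la t\ra^{-\delta}$. Hence $e^{itH}e^{-itH_0}f$ converges in $H^{-1}$. It is bounded in $H^1$, so it converges in $L^2$, and $W_\pm$ exist. Taking the Abel limit we obtain, for Schwartz functions $f$,
\begin{equation}\label{stat}
W\chi f=\chi f-\lim_{\ep\downarrow0}\int\chi(\lam)R(\lam^2+i\ep)PE(\lam)f\,d\lam .
\end{equation}

\begin{definition}
We say that $H$ satisfies (A) on $I$ with constant $C_*$ if the norms of the coefficients in $S(\delta,s)$ and the inverse of the ellipticity constant are at most $C_*$, and
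\[
\|R(\zeta)\|_{H^{-1}_\sigma\to H^1_{-\sigma}}\le C_*\qquad(\re\zeta\in I^2,\ 0<\im\zeta\le1).
\]
\end{definition}

Under (A), all implicit constants will depend on $H$ only through $C_*$. The proof of the next lemma is Agmon's.

\begin{lemma}\label{lap}
{\rm(1)} If $\lam_0>0$ and $\lam_0^2$ is not an eigenvalue of $H$, then $H$ satisfies {\rm(A)} on a neighbourhood of $\lam_0$.

{\rm(2)} Let $H^{[j]}=H_0+P^{[j]}$ be a sequence of operators with coefficients bounded in $S(\delta,s)$, with a common ellipticity constant, and with $\mu(P^{[j]})\to0$. Then, for any $I$, all but finitely many $H^{[j]}$ satisfy {\rm(A)} on $I$ with a common constant.
\end{lemma}

\begin{proof}
Suppose not. Then there are $\zeta_n\to\lam_0^2>0$ with $\im\zeta_n>0$, and $u_n\in H^1$, such that
\[
\|u_n\|_{H^1_{-\sigma}}=1,\qquad f_n=(H_0+P^n-\zeta_n)u_n\to0\ \text{ in }H^{-1}_\sigma .
\]
Here $P^n=P$ in case (1), and $P^n$ is a subsequence of $P^{[j]}$ in case (2). The identity $u_n=R_0(\zeta_n)(f_n-P^nu_n)$ shows that $u_n$ is bounded in $H^1_{-\tau}$ for every $\tau>1/2$. So a subsequence converges to some $u$, weakly in $H^1_{-\sigma}$ and strongly in $H^0_{-\sigma}$. Ellipticity gives $\|u_n\|_{H^1_{-\sigma}}\les\|u_n\|_{H^0_{-\sigma}}+\|f_n\|_{H^{-1}_\sigma}$, whence $u\ne0$.

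In case (2), $P^nu_n\to0$ weakly in $H^{-1}_\sigma$, so $u=0$, a contradiction. In case (1), $u=-G(\lam_0)Pu$. As $(Pu,u)$ is real, the Fourier transform of $Pu$ vanishes on $|\xi|=\lam_0$. By \cite[Theorem 3.2]{Ag}, $Pu\in H^{-1}_\tau$ with $\tau>1/2$ then implies $u\in H^1_{\tau-1}$, and so $Pu\in H^{-1}_{\tau+\delta-1}$. Iteration gives $u\in H^1$, and $\lam_0^2$ is an eigenvalue.
\end{proof}

For $k\ge2$ let $P_k$ have the coefficients $\phi_{2^k}v_{\alpha\alpha'}$. Let $R_k$ and $W_k$ be the resolvent and the wave operator of $H_k=H_0+P_k$. The coefficients of $Q_l=P_l-P_{l-1}$ are supported in $2^{l-2}\le|x|\le2^l$, and
\begin{equation}\label{tail}
\|Q_l\|_{H^1_{-\sigma}\to H^{-1}_\sigma}+\|P-P_l\|_{H^1_{-\sigma}\to H^{-1}_\sigma}\les2^{-(\delta-2\sigma)l}.
\end{equation}

\begin{lemma}\label{trunc}
Assume {\rm(A)}. There is $k_*$ such that the following holds for $k\ge k_*$.

{\rm(1)} $R_k(\zeta):H^{-1}_\sigma\to H^1_{-\sigma}$ is bounded uniformly in $k$ and in $\zeta$ as in {\rm(A)}.

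{\rm(2)} For $\rho\ge2^k$, the operator $\phi_\rho R_k\phi_\rho:H^{-1}\to H^1$ extends smoothly to $\im\zeta=0$. Its $n$-th derivative has norm $\les\rho^{C(n,d)}$.

{\rm(3)} $W_k\chi f\to W\chi f$ in $H^1_{-\sigma}$ as $k\to\infty$, for Schwartz functions $f$.
\end{lemma}

\begin{proof}
Statement (1) follows from \eqref{tail} by a Neumann series. Statement (3) follows from \eqref{stat}, \eqref{tail} and $RP-R_kP_k=R(P-P_k)(1-R_kP_k)$.

For (2) we use an identity of the type introduced by Vodev \cite{Vo}. Let $\psi=\phi_{4\rho}$. Since $P_k(1-\psi)=0$, we have
\[
R_k(1-\psi)=(1-\psi-R_k[\Delta,\psi])R_0,\qquad(1-\psi)R_k=R_0(1-\psi+[\Delta,\psi]R_k).
\]
Inserting $1=\psi(2-\psi)+(1-\psi)^2$ into $\pa_\zeta R_k=R_k^2$ gives
\[
\pa_\zeta R_k=R_k\psi(2-\psi)R_k+(1-\psi-R_k[\Delta,\psi])(\pa_\zeta R_0)(1-\psi+[\Delta,\psi]R_k).
\]
Multiply by $\phi_{16\rho}$ on both sides. We obtain a quadratic differential equation for $\phi_{16\rho}R_k\phi_{16\rho}$, an operator of norm $\les\rho^2$ by (1). By \eqref{free}, each derivative of the coefficients of this equation is bounded by a power of $\rho$. Induction on $n$ proves (2).
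\end{proof}

From now on $R_k$ stands for $R_k(\lam^2+i0)$, $\lam\in I$. Put $\U_k=1-R_kP_k$ and $T_k=(P_kR_k-1)P_k$. The resolvent equation and \eqref{stat} give
\begin{gather}
\U_k=1+GT_k,\qquad R_k=\U_kG,\qquad W_k\chi=\int\chi(\lam)\U_kE(\lam)\,d\lam,\label{U}\\
\U_k=\U_m-\sum_{m<l\le k}\U_kGQ_l\U_m\qquad(k>m\ge k_*).\label{rec}
\end{gather}

\begin{lemma}\label{fact}
There are finitely many $p_\iota\in C^\infty(\R^d\setminus0)$, homogeneous of degree $0$, and $q_\iota\in C_0^\infty(\R^d\setminus0)$ with the following property. For $\lam\in I$ and $|x|\ge\max(2,10|y|)$, the kernel
\[
G(\lam)(x,y)-\frac{\pi i}{\lam}\sum_\iota p_\iota(x)\,\big(q_\iota(D)E(\lam)\big)(x,y)
\]
and all its derivatives in $x,y,\lam$ are $O(|x|^{-N})$. For $|y|\ge\max(2,10|x|)$ the same holds with $p_\iota(-y)$ and $O(|y|^{-N})$.
\end{lemma}

\begin{proof}
Let $p_\iota$ be a partition of unity on the unit sphere with supports of diameter at most $1/10$, and pick a unit vector $\omega_\iota\in\supp p_\iota$. Let $q_\iota(\xi)=\beta(|\xi|)q(\omega_\iota\cdot\xi/|\xi|)$, where $q$ is smooth, $q=1$ on $[1/4,1]$ and $q=0$ on $[-1,-1/4]$. Where the factor $p_\iota$ does not vanish, $w=x-y$ satisfies $\omega_\iota\cdot w\ge|w|/2$.

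The multiplier $(1-\beta)G$ has a smooth symbol, so its kernel decreases rapidly. The kernel of $\beta G-\pi i\lam^{-1}q_\iota(D)E(\lam)$ is a constant times
\[
\int_0^\infty\!\!\int e^{iw\cdot\xi-it(|\xi|-\lam)}\frac{\beta-q_\iota}{|\xi|+\lam}\,d\xi dt
-\int_{-\infty}^0\int e^{iw\cdot\xi-it(|\xi|-\lam)}\frac{q_\iota}{|\xi|+\lam}\,d\xi dt .
\]
In both integrals $|w-t\xi/|\xi||\gtrsim|w|+|t|$. Integration by parts in $\xi$ finishes the proof.
\end{proof}

\section{Integral operators $\Omega[A]$ and $\Sigma[A]$}

\begin{definition}
A \emph{vertex of radius} $\rho\ge1$ is a smooth family of operators $A(\lam):H^1\to H^{-1}$ which vanishes for $\lam\notin I$ and whose Schwartz kernels are supported in $B_\rho\times B_\rho$. We put $\|A\|_n=\max_{m\le n}\sup_\lam\|\pa_\lam^mA(\lam)\|_{H^1\to H^{-1}}$ and
\[
\Omega[A]=\int\beta\,(|D|-\lam-i0)^{-1}A(\lam)E(\lam)\,d\lam,\qquad
\Sigma[A]=\int E(\lam)A(\lam)E(\lam)\,d\lam .
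\]
The \emph{amplitude} of $A$ is $\Theta(z,\eta)=e^{-iz\cdot\eta}(A(|\eta|)e^{i\eta\cdot})(z)$.
\end{definition}

Writing $(|\xi|+\lam)^{-1}=\int_0^\infty e^{-\tau(|\xi|+\lam)}d\tau$, we get
\begin{equation}\label{GA}
\Big\|\int\beta GA(\lam)E(\lam)\,d\lam\Big\|_\pp
=\Big\|\int_0^\infty e^{-\tau|D|}\Omega[A]e^{-\tau|D|}d\tau\Big\|_\pp\les\|\Omega[A]\|_\pp,
\end{equation}
because $\Omega[A]$ is localized to a fixed frequency annulus on both sides. For $q\in C_0^\infty(\R^d\setminus0)$, a comparison of kernels in the Fourier variables gives
\begin{equation}\label{prod}
\Omega[Aq(D)EA']=\Omega[A]q(D)\Sigma[A'],\qquad\Sigma[Aq(D)EA']=\Sigma[A]q(D)\Sigma[A'].
\end{equation}
A scalar factor $h(\lam)$ in $A$ produces the factor $h(|D|)$ on the right.

In the rest of this section $K$ denotes either $\Omega[A]$ or $\Sigma[A]$, and also its kernel. It is a constant times the integral of
\[
K_t=\beta e^{-it|D|}\int e^{it\lam}A(\lam)E(\lam)\,d\lam
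\]
over $t>0$ or over $t\in\R$, respectively. We put
\[
\theta(x)=(1+|x|/\rho)^{-\frac{d-1}2},\qquad
\Gamma(x,y)=\big||x|-|y|\big|+\frac{|x-y|}{1+|x|/\rho}.
\]
The set $\{y:\Gamma(x,y)\le L\}$ lies in the intersection of a spherical shell of thickness $2L$ with a ball of radius $L(1+|x|/\rho)$. Hence
\begin{equation}\label{vol}
|\{y:\Gamma(x,y)\le L\}|\les L^d\theta(x)^{-2}.
\end{equation}
We also note that
\begin{equation}\label{theta}
\|\la x-\cdot\ra^{-\frac{d-1}2}\|_{L^2(B_{2\rho})}\les\rho^{1/2}\theta(x).
\end{equation}

\subsection{Size and localization of the kernel}

\begin{lemma}\label{L2}
With $b=\rho\|A\|_0$ we have
\[
\|K\|_{2\to2}\les b,\qquad\|K(x,\cdot)\|_2\les b\,\theta(x),\qquad\|K(\cdot,y)\|_2\les b\,\theta(y).
\]
\end{lemma}

\begin{proof}
Let $\mathcal N(f)^2=\int_\R\|\beta e^{it|D|}f\|^2_{H^1(B_{2\rho})}dt$. By Schwarz's inequality and Plancherel's theorem in $(t,\lam)$,
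\[
|(Kf,g)|\les\|A\|_0\,\mathcal N(f)\mathcal N(g).
\]
By \eqref{led}, $\mathcal N(f)\les\rho^{1/2}\|f\|_2$. If $f$ is the unit point mass at $x$, then $\mathcal N(f)\les\rho^{1/2}\theta(x)$ by \eqref{J} and \eqref{theta}.
\end{proof}

\begin{lemma}\label{loc}
Let $1\le M\le\rho$. Suppose that
\begin{equation}\label{amp}
\sup_\eta\|\pa_z^\alpha\pa_\eta^\nu\Theta(\cdot,\eta)\|_{H^{-1}}\le C_{\alpha\nu}(M/\rho)^{|\alpha|}M^{|\nu|}
\end{equation}
for all $\alpha,\nu$ if $M<\rho$, and for $\alpha=0$ and all $\nu$ if $M=\rho$. Then
\[
|K(x,y)|+|K(y,x)|\les\rho^{2d+1}\theta(x)^2\big(1+\Gamma(x,y)/M\big)^{-N}.
\]
The implicit constant is bounded by a multiple of $\max C_{\alpha\nu}$, taken over $|\alpha|+|\nu|\le C(N,d)$.
\end{lemma}

\begin{proof}
For $h\in C_0^\infty((\R^d\setminus0)^2)$ define
\[
K_t[h,\Theta](x,y)=\iint e^{i(x\cdot\xi-y\cdot\eta)-it(|\xi|-|\eta|)}h(\xi,\eta)\,\hat\Theta(\xi-\eta,\eta)\,d\xi d\eta,
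\]
where $\hat\Theta$ is the Fourier transform in the first variable. The kernel of $K_t$ has this form.

(i) By \eqref{amp} with $\alpha=0$,
\[
h(\xi,\eta)\Theta(\cdot,\eta)=\iint e^{i(w\cdot\xi+w'\cdot\eta)}F_{w,w'}\,dwdw',\qquad
\|F_{w,w'}\|_{H^{-1}}\les\la w\ra^{-N}\la w'/M\ra^{-N},
\]
with $F_{w,w'}$ supported in $B_\rho$. Insert in $\xi$ and in $\eta$ a radial cut-off, vanishing near $0$, which equals $1$ on the support of $h$, and let $J_t$ be the corresponding wave kernel. Then $K_t[h,\Theta](x,y)$ is a constant times the integral in $w,w'$ of the pairing of $F_{w,w'}$ with
\[
z\mapsto J_t(x+w-z)J_{-t}(z-y+w').
\]
Put $e(x,y)=\inf_{|z|\le2\rho}\big||x-z|-|y-z|\big|$. Then \eqref{J} yields
\begin{equation}\label{Kt}
|K_t[h,\Theta](x,y)|\les\rho^{2d}\la t\ra^{1-d}\Big\la\frac{|x|-|t|}\rho\Big\ra^{-N}\Big\la\frac{e(x,y)}M\Big\ra^{-N}.
\end{equation}
We have $\int_\R\la t\ra^{1-d}\la(|x|-|t|)/\rho\ra^{-N}dt\les\rho\,\theta(x)^2$ and $\Gamma\le2e+10\rho$. This proves the bound for $K(x,y)$ when $M=\rho$.

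(ii) Let $M<\rho$. Multiplication by $x-y$ amounts to an integration by parts with $\pa_\xi+\pa_\eta$, an operator which annihilates $\xi-\eta$. The derivative falls on $h$, or on the second argument of $\hat\Theta$, or on the phase. In the last case it produces $t(\xi/|\xi|-\eta/|\eta|)$, which is $t$ times a smooth matrix applied to $\xi-\eta$. Consequently, for $|\nu'|=n$, the function $(x-y)^{\nu'}K_t[h,\Theta]$ is a finite sum of terms
\[
t^{|\alpha|}K_t[h',\pa_z^\alpha\pa_\eta^\nu\Theta],\qquad|\alpha|+|\nu|\le n .
\]
By \eqref{amp}, each of them obeys \eqref{Kt} with the extra factor $(M(1+|t|/\rho))^n$. Since $1+|t|/\rho\les(1+|x|/\rho)\la(|x|-|t|)/\rho\ra$, we may multiply the right side of \eqref{Kt} by
\[
\Big\la\frac{|x-y|}{M(1+|x|/\rho)}\Big\ra^{-N}.
\]
It remains to observe that $\big||x|-|y|\big|\le e(x,y)+C|x-y|/(1+|x|/\rho)$. This is trivial for $|x|\le4\rho$. For $|x|>4\rho$ it holds because the gradient of $|x-z|-|y-z|$ in $z\in B_{2\rho}$ is at most $4|x-y|/|x|$. Integration in $t$ gives the bound for $K(x,y)$.

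(iii) The ratio of $1+|x|/\rho$ and $1+|y|/\rho$, taken in either order, is at most $1+\Gamma(y,x)/M$. Hence $\theta(y)^2\le\theta(x)^2(1+\Gamma(y,x)/M)^{d-1}$ and $1+\Gamma(x,y)/M\le(1+\Gamma(y,x)/M)^2$. The bound for $K(y,x)$ follows.
\end{proof}

Take $M=\rho$ and $N=d+1$ in Lemma \ref{loc}, and apply \eqref{vol} and Schur's test. We find $n_1$, $C_0$ and $C_1$, depending only on $d$, such that for every vertex and every $1\le p\le\infty$
\begin{equation}\label{crude}
\|K\|_\pp\les\rho^{C_0}\max_{|\nu|\le n_1}\sup_\eta\|\pa_\eta^\nu\Theta(\cdot,\eta)\|_{H^{-1}}\les\rho^{C_1}\|A\|_{n_1}.
\end{equation}

\subsection{Born terms at a single scale}

\begin{proposition}\label{block}
Let $p$ be admissible. There is $\ep_1>0$, independent of $n$, with the following property. Let $\rho\ge4$ be a power of $2$ and let $\chi_1$ be smooth and supported in $I$. For $1\le i\le n$ let $X_i=D^{\alpha_i}u_iD^{\alpha_i'}$, where
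\[
|\alpha_i|,|\alpha_i'|\le1,\qquad\supp u_i\subset B_{\rho/2},\qquad\|u_i(\rho\,\cdot)\|_{C^s(\R^d)}\le\rho^{-\delta}.
\]
Then $A=\chi_1(\lam)X_1GX_2\cdots GX_n$ satisfies $\|\Omega[A]\|_\pp+\|\Sigma[A]\|_\pp\le C_n\rho^{-\ep_1}$.
\end{proposition}

\begin{proof}
(i) We decompose each coefficient $u=u_i$ in frequency. Take $\varphi\in C_0^\infty(B_{1/4})$ with integral $1$ whose moments of orders $1,\dots,\lfloor s\rfloor+1$ vanish. Write $\varphi_r=r^{-d}\varphi(\cdot/r)$, so that $-\pa_r\varphi_r=\dv (x\varphi)_r$. For $M=2,4,\dots,\rho$ put
\[
u^1=\varphi_\rho*u,\qquad u^M=\dv F^M,\qquad F^M=\int_{\rho/M}^{2\rho/M}(x\varphi)_r*u\,dr,
\]
where for $M=\rho$ the lower limit is replaced by $0$. Then $u=\sum_Mu^M$, and all these functions are supported in $B_\rho$. Taylor's formula gives
\begin{equation}\label{uM}
\|\pa^\alpha u^M\|_\infty\les\rho^{-\delta}M^{-s}(M/\rho)^{|\alpha|},\qquad
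\|F^M\|_\infty\les\rho^{1-\delta}M^{-s-1}.
\end{equation}
For $M=\rho$ the first bound is asserted only for $\alpha=0$.

There are $O((\log\rho)^n)$ choices of pieces, so it suffices to treat $A$ with each $u_i$ replaced by one piece $u_i^{M_i}$. Let $M=\max M_i$. By \eqref{free} and \eqref{uM}, Lemma \ref{L2} applies with
\[
b=\rho^{n(1-\delta)}M^{-s}.
\]

(ii) We claim that \eqref{amp} holds with an extra factor $\rho^{C(n)}$ on the right. For $M=\rho$ this follows from \eqref{free}. Let $M<\rho$. The amplitude is obtained by applying to the function $1$ the product defining $A$, with $\lam=|\eta|$, with $D$ replaced by $D+\eta$, and with $G$ replaced by $G_\eta=(|D|^2+2\eta\cdot D-i0)^{-1}$. Now
\[
\pa_\eta^\nu G_\eta=(-2D)^\nu\,e^{-iz\cdot\eta}(\pa_\zeta^{|\nu|}R_0)(|\eta|^2+i0)\,e^{iz\cdot\eta}.
\]
Derivatives in $z$, including these factors $D^\nu$, commute with Fourier multipliers and can be moved onto the coefficients. There each costs $M/\rho$, by \eqref{uM}. Each derivative $\pa_\zeta$ costs $\rho$, by \eqref{free}. So a derivative in $\eta$ costs at most $M$, and the claim follows.

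(iii) Suppose that $\|K(x,\cdot)\|_2+\|K(\cdot,x)\|_2\les b_1\theta(x)$, where $b/\rho\le b_1\le b$, and let $\ep>0$. Use Schwarz's inequality and \eqref{vol} on the set $\Gamma(x,y)\le M\rho^\ep$, and Lemma \ref{loc} with large $N$ on its complement. We obtain
\[
\sup_x\int\big(|K(x,y)|+|K(y,x)|\big)dy\les b_1(M\rho^\ep)^{d/2}.
\]
Interpolation with the $L^2$ bound gives
\begin{equation}\label{cell}
\|K\|_\pp\les\rho^{\ep d/2}\,b\,M^{d\gamma}(b_1/b)^{2\gamma}.
\end{equation}
If $n\ge2$ we take $b_1=b$. Then $bM^{d\gamma}\le\rho^{-2(\delta-1)}\max(1,\rho^{d\gamma-s})$, which is a negative power of $\rho$ by \eqref{adm}.

(iv) Let $n=1$. The derivatives in $X_1$ can be taken out of $K$ as Fourier multipliers with symbols in $C_0^\infty$, so we may suppose that $X_1=u^M$. We show that one may take
\begin{equation}\label{b1}
b_1=b\min(1,\rho^{1/2}/M).
\end{equation}
We may assume $M\ge2$. We estimate the rows of $\int_0^\infty K_t\,dt$. Negative times are symmetric, and the adjoint has the same form.

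Put $w(t)=e^{it|D|}\chi_1(|D|)f$, $r=|z-x|$, $\omega=(z-x)/r$ and $J=J_t(x-z)$. Integrating by parts first in $z$ and then in $t$, we get
\begin{multline*}
\int_0^\infty K_tf(x)\,dt=\int_0^\infty\!\!\int J\,(\dv F^M)\,w\,dzdt
=-\int_0^\infty\!\!\int J\,F^M\cdot(\nabla w+\omega\pa_tw)\,dzdt\\
-\int_0^\infty\!\!\int(F^M\cdot\omega)\,w\,(\pa_t+\pa_r)J\,dzdt-\int(F^M\cdot\omega)\,J_0(x-z)\,w(0,z)\,dz .
\end{multline*}
The function $w$ solves the wave equation. Its energy flux through the cone $t=r+\tau$ does not exceed its energy, so
\[
\int|\nabla w+\omega\pa_tw|^2(r+\tau,z)\,dz\les\|f\|_2^2\qquad(\tau\in\R).
\]
On this cone $|J|\les\la r\ra^{-(d-1)/2}\la\tau\ra^{-N}$. By \eqref{theta}, the first term is therefore
\[
\les\|F^M\|_\infty\,\rho^{1/2}\theta(x)\|f\|_2 .
\]
The second term has the same bound. Indeed, $\|\la t\ra^{-1}w\|_{L^2(\R^{1+d})}\les\|f\|_2$, and the norm of $\la t\ra(\pa_t+\pa_r)J$ in $L^2(\R_+\times B_\rho)$ is $\les\rho^{1/2}\theta(x)$ by \eqref{J} and \eqref{theta}. Schwarz's inequality gives this bound for the third term as well. In view of \eqref{uM}, this proves \eqref{b1}.

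Apart from the factor $\rho^{\ep d/2}$, the right side of \eqref{cell} is now
\[
\rho^{1-\delta}M^{d\gamma-s}\min(1,\rho/M^2)^\gamma .
\]
Its maximum over $1\le M\le\rho$ is attained at $M=1$, $M=\rho^{1/2}$ or $M=\rho$. The exponents of $\rho$ at these points are
\[
1-\delta,\qquad1-\delta+(d\gamma-s)/2,\qquad1-\delta-s+(d-1)\gamma,
\]
and all three are negative by \eqref{adm}. A small choice of $\ep$ completes the proof.
\end{proof}

\section{$W_-$ for intermediate energy}

In this section $H$ satisfies (A) on $I$ and $p$ is admissible. We prove a quantitative form of Theorem \ref{main}\,(1).

\begin{theorem}\label{quant}
There are $C,c>0$, depending on $H$ only through $C_*$, such that
\[
\|(W-1)\chi\|_\pp\le C\mu(P)^c .
\]
\end{theorem}

For $k\ge k_*$ we have $\beta(W_k-1)\chi=\int\beta G\chi(\lam)T_kE(\lam)\,d\lam$ by \eqref{U}. Also $\|P_k(z^\nu e^{iz\cdot\eta})\|_{H^{-1}}\les2^{(|\nu|+d)k}\mu$. So Lemma \ref{trunc}, \eqref{GA} and the first inequality of \eqref{crude} give
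\begin{equation}\label{base}
\|\beta(W_k-1)\chi\|_\pp\les2^{C_2k}\mu
\end{equation}
with $C_2=C_2(d)$. The main step is the following.

\begin{proposition}\label{incr}
There is $\ep>0$ such that $\|\beta(W_k-W_{k-1})\chi\|_\pp\les2^{-\ep k}$ for $k>k_*$.
\end{proposition}

\begin{proof}
We shall choose first a small $\kappa\in(0,1/2)$ and then a large integer $n_0$, both independent of $k$. By \eqref{base} we may assume that $k$ is large in terms of them. Put
\[
m_n=\lfloor\kappa k/n\rfloor,\qquad1\le n\le n_0,
\]
so that $m_{n_0}\ge k_*$. Exponents denoted by $C_3,C_4$ depend only on $d$.

\smallskip
\emph{Step 1. The expansion.} A \emph{word of length} $n$ is a product
\[
\mathcal W(\lam)=\U_{k_0}GQ_{l_1}\U_{k_1}GQ_{l_2}\cdots GQ_{l_n}\U_{k_n},\qquad k_*\le k_i\le k,\quad l_i\le k .
\]
Its \emph{contribution} is $\int\beta\chi(\lam)\mathcal W(\lam)E(\lam)\,d\lam$. We call the word \emph{reduced} if all $k_i\le m_n$. By \eqref{U} and \eqref{rec}, the operator $-\beta(W_k-W_{k-1})\chi$ is the contribution of the word $\U_kGQ_k\U_{k-1}$.

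Given a word of length $n<n_0$, apply \eqref{rec} with $m=m_n$ successively to each factor $\U_{k_i}$ with $k_i>m_n$. Up to signs, the word becomes the sum of one reduced word of length $n$ and at most $(n+1)k$ words of length $n+1$. Each of the latter has the old indices $l_i$ and one new index $l>m_n$.

Repeating this, we write $\U_kGQ_k\U_{k-1}$ as a signed sum of $O(k^{n_0})$ words, each either reduced or of length $n_0$. In any of these words, of length $n$, one index $l_i$ equals $k$, and the others exceed $m_1,\dots,m_{n-1}$ respectively. In particular
\begin{equation}\label{levels}
\min_il_i>m_n,\qquad\sum_il_i\ge\kappa k\sum_{i=1}^{n-1}\frac1i\ge\kappa k\log n .
\end{equation}

\smallskip
\emph{Step 2. Reduced words.} Substitute $\U_{k_i}=1+GT_{k_i}$ into a reduced word of length $n$. We get a bounded number of terms
\[
GX_1GX_2\cdots GX_r,\qquad r\le2n+1,
\]
in which each $X_i$ is some $Q_l$ or some $T_{k'}$. Give $Q_l$ the \emph{level} $l$ and every $T_{k'}$ the level $m_n$. The kernel of a factor of level $l$ is supported in $B_{2^l}\times B_{2^l}$. By \eqref{GA} it suffices to estimate $\Omega[\chi X_1G\cdots GX_r]$.

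Cut the product at each $G$ whose two neighbours have levels differing by at least $6$. By \eqref{levels}, the neighbour of higher level is some $Q_l$, and it is supported in $|x|\ge2^{l-2}$. The other is supported in $|x|\le2^{l-6}$. So Lemma \ref{fact} applies at each cut.

The remainder in that lemma, restricted to these supports, is $O(2^{-Nm_{n_0}})$ with all its derivatives, for every $N$. Every other factor, together with $n_1$ derivatives in $\lam$, is bounded by a power of $2^k$. By \eqref{crude} with $\rho=2^k$, the terms which contain a remainder have norm $\les2^{-k}$.

In the other terms we absorb each function $p_\iota$ into the adjacent $Q_l$. This preserves the form of $Q_l$ and the bounds on its coefficients. Take a smooth $\chi_1$ supported in $I$ with $\chi_1\chi=\chi$. By \eqref{prod}, each term becomes
\[
\Omega[A_1]\,q_1(D)\,\Sigma[A_2]\,q_2(D)\cdots\Sigma[A_{r'}]\,q_{r'}(D),
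\]
with fixed symbols $q_i\in C_0^\infty(\R^d\setminus0)$. Each block $A_i$ is $\chi_1(\lam)$ times a product of consecutive factors $X$ separated by $G$'s. The levels within a block differ by at most $12n_0$.

If a block contains no factor $T$, then Proposition \ref{block} bounds its operator by $C2^{-\ep_1l}$, where $l$ is its highest level. This applies to a block containing a factor of level $k$, since $k-12n_0>m_n$.

If a block contains a factor $T$, its radius is $\les2^{m_n}$. If it has $r_i$ factors $X$, then Lemma \ref{trunc}\,(2), \eqref{free} and \eqref{crude} bound its operator by $C2^{C_3r_im_n}$. As $\sum r_i\le3n$ and $nm_n\le\kappa k$, the contribution of the word has norm
\[
\les2^{-\ep_1k}\,2^{3C_3\kappa k}+2^{-k}.
\]
We fix $\kappa$ so that $3C_3\kappa\le\ep_1/2$. This choice does not involve $n_0$.

\smallskip
\emph{Step 3. Words of length $n=n_0$.} By \eqref{U} such a word satisfies $\chi\mathcal W=GA$, with the vertex of radius $2^k$
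\[
A=\chi(\lam)(1+T_{k_0}G)\,Q_{l_1}R_{k_1}Q_{l_2}\cdots R_{k_{n-1}}Q_{l_n}\,\U_{k_n}.
\]
In each term of a derivative $\pa_\lam^mA$ with $m\le n_1$, at most $n_1$ of the resolvents $R_{k_i}$ are differentiated. We bound these, and the two end factors, by powers of $2^k$, using Lemma \ref{trunc}\,(2) and \eqref{free}. The remaining resolvents are bounded uniformly by Lemma \ref{trunc}\,(1), and the $Q_l$ are bounded by \eqref{tail}. By \eqref{crude} and \eqref{levels}, the contribution of the word has norm
\[
\les2^{C_4k}\,2^{-(\delta-2\sigma)\sum l_i}\le2^{C_4k-(\delta-2\sigma)\kappa k\log n_0}.
\]
We fix $n_0$ so large that this is at most $2^{-k}$. Summation over the $O(k^{n_0})$ words proves the proposition.
\end{proof}

It remains to remove the cut-off $\beta$ on the left.

\begin{lemma}\label{Z}
Let $\psi\in C_0^\infty(\R)$ and $Z=\psi(H)-\psi(H_0)$. There is $0<c<1$ such that, for $|x-x'|\le1$,
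\[
|Z(x,y)|\les\mu^c\ax^{-c}\la x-y\ra^{-N},\qquad|Z(x,y)-Z(x',y)|\les|x-x'|^c\la x-y\ra^{-N}.
\]
\end{lemma}

\begin{proof}
For operators in divergence form with real principal coefficients and bounded lower order coefficients, the heat kernel at time $1$ satisfies Gaussian upper bounds and Gaussian H\"older estimates. The constants depend only on the ellipticity constant and the bounds for the coefficients (\cite{Au}). Writing $\psi(H)=e^{-H}\psi_1(H)e^{-H}$, we see that $Z(x,y)$ is bounded and uniformly H\"older continuous in $(x,y)$, say of order $\vartheta$.

Let $1_x$ be the indicator function of the unit ball centred at $x$. We claim that
\begin{equation}\label{off}
\|1_xZ1_y\|_{2\to2}\les\min\big(\mu,\ \ax^{-1},\ \la x-y\ra^{-N}\big).
\end{equation}
By the Helffer--Sj\"ostrand formula it suffices to prove these bounds for $R(\zeta)-R_0(\zeta)$, with $\zeta$ in a bounded set and with a loss of a power of $|\im\zeta|$. The first follows from $R-R_0=-RPR_0$, H\"older's inequality and $H^1\subset L^{2d/(d-1)}$. The second follows from $R-R_0=-R_0PR$ and the decay of the coefficients. The third is the Combes--Thomas estimate.

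Averaging over balls of radius $r\le1$ gives $|Z(x,y)|\les r^\vartheta+r^{-d}\|1_xZ1_y\|_{2\to2}$. Hence $|Z(x,y)|\les\|1_xZ1_y\|_{2\to2}^{\vartheta/(\vartheta+d)}$. Geometric means of the bounds in \eqref{off} and of the H\"older bound give the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Choose a real $\psi$ supported in $I^2$ with $\psi(\lam^2)=1$ on $\supp\chi$. Take $\beta=\phi(D/\Lambda)-\phi(\Lambda D)$ with a large $\Lambda$, and put $Y=(1-\beta)Z$.

By Lemma \ref{Z}, $Z$ and $Y$ have norm $\les\mu^c$ in every $L^q$, uniformly in $\Lambda$. If $\|f\|_\infty\le1$, then $Zf$ is uniformly H\"older continuous and is $O(\ax^{-c})$. Hence $\|Y\|_{\infty\to\infty}\les\Lambda^{-c}$. Since $Y^2=(1-\beta)Y^*Z$, we also have $\|Y^2\|_{1\to1}\les\Lambda^{-c}$. We fix $\Lambda$ so that $\|Y^2\|_{q\to q}\le1/2$ for all $1\le q\le\infty$.

The intertwining property gives $W\chi=\psi(H)W\chi$, and $(1-\beta)\psi(H_0)=0$. So $(1-\beta)W\chi=YW\chi$, that is,
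\begin{equation}\label{remove}
(W-1)\chi=(1-Y)^{-1}\big(\beta(W-1)\chi+Y\chi\big).
\end{equation}
The Neumann series for $(1-Y)^{-1}$ converges both in $L^2$ and in $L^p$. By Lemma \ref{trunc}\,(3), Proposition \ref{incr} and \eqref{base},
\[
\|\beta(W-1)\chi\|_\pp\les2^{-\ep k}+2^{C_2k}\mu\qquad(k\ge k_*).
\]
Optimizing in $k$, we bound this by a constant times a positive power of $\mu$. The theorem follows from \eqref{remove}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(1)}]
By Lemma \ref{lap}\,(1) and a partition of unity, we may assume that $\chi$ is supported in the interior of an interval on which (A) holds. Then Theorem \ref{quant} applies.
\end{proof}

\section{The cases of high energy and of low energy}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(2)} and {\rm(3)}]
Take $\chi\in C_0^\infty((1/2,2))$ with $\sum_{j\in\mathbb Z}\chi(2^{-j}\lam)=1$ for $\lam>0$, and let $I=[1/4,4]$. Let $H^{[j]}=H_0+P^{[j]}$ have the coefficients
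\[
v^{[j]}_{\alpha\alpha'}(x)=2^{-j(2-|\alpha|-|\alpha'|)}v_{\alpha\alpha'}(2^{-j}x),
\]
and let $W^{[j]}$ be its wave operator. By dilation,
\[
\|(W-1)\chi(2^{-j}|D|)\|_\pp=\|(W^{[j]}-1)\chi\|_\pp .
\]

In case (2) we consider $j\ge0$. Since $V\in C^s_{\rm loc}$ and $\delta\le2$, we have for $\rho\ge1$
\[
\|V^{[j]}(\rho\,\cdot)\|_{C^s(\{1\le|x|\le4\})}\les4^{-j}\min\big(1,(2^{-j}\rho)^{-\delta}\big)\le\rho^{-\delta}.
\]
So $V^{[j]}$ is bounded in $S(\delta,s)$, and $\mu(P^{[j]})=2^{-3j/2}\mu(P)$.

In case (3) we consider $j\le0$. The coefficients $v_{\alpha\alpha'}(2^{-j}x)$ are bounded in $S(\delta,s)$, the ellipticity constant is unchanged, and $\mu(P^{[j]})=2^{j/2}\mu(P)$.

In both cases Lemma \ref{lap}\,(2) and Theorem \ref{quant} give
\[
\|(W-1)\chi(2^{-j}|D|)\|_\pp\les2^{-c|j|}
\]
for large $|j|$ of the relevant sign. These bounds are summable, and $\chi_{\ge a}(|D|)$ and $\chi_{\le a}(|D|)$ are bounded in every $L^p$. For small $a$ this already proves (3). In general a compact range of energies is left. It contains no eigenvalue, by \cite{Ka} in case (2) and by assumption in case (3), so statement (1) applies to it.
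\end{proof}

\section{The case $p$ is not admissible}

As in \cite{GV,EGG}, the obstruction comes from the first Born term. Our test functions nearly attain its $L^2$ norm, and this makes the higher terms negligible.

\begin{lemma}\label{ex}
Let $1\le p<2$ and let $\chi$ be as in Theorem \ref{sharp}. Let $(M,L)$ be either $(\rho,\rho^{d-1})$ or $(\rho^\kappa,\rho^{\kappa d})$, where $0<\kappa<1/2$ is fixed. For all large $\rho$ there are a real $u\in C_0^\infty(\{\rho/2<|x|<\rho\})$ with $\|\pa^\alpha u\|_\infty\les(M/\rho)^{|\alpha|}$, and nonzero Schwartz functions $f,g$ with $\chi f=f$ and $\chi g=g$, such that
\[
\Big|\int_{-\infty}^0(ue^{-itH_0}f,e^{-itH_0}g)\,dt\Big|\gtrsim\rho\|f\|_2\|g\|_2,\qquad
\|f\|_p\|g\|_{p'}\les L^{-\gamma}\|f\|_2\|g\|_2 .
\]
\end{lemma}

\begin{proof}
(i) Let $M=\rho$. Let $F_1$ be an even smooth function on $\mathbb S^{d-1}$ with $0\le F_1\le1$. We require it to be supported in the caps of radius $c/\rho$ about $\pm e_d$, where $c$ is small and fixed, and to equal $1$ on the caps of half that radius. Let $F_2=1$, and put $w_i(x)=\int e^{ix\cdot\omega}F_i(\omega)\,d\omega$. These functions are real, and for $\rho/2<|x|<\rho$
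\begin{align*}
w_1&=\|F_1\|_1\big(\cos x_d+O(c)\big),\qquad\|F_1\|_1\sim\rho^{1-d},\\
w_2&=c_d|x|^{-\frac{d-1}2}\big(\cos(|x|-(d-1)\pi/4)+O(\rho^{-1})\big).
\end{align*}
Fix a nonzero $\varphi\ge0$ in $C_0^\infty(\{1/2<|x|<1\})$, supported away from the $x_d$-axis, and set
\[
u=\rho^{3(d-1)/2}\varphi(x/\rho)\,w_1w_2 .
\]
All derivatives of $u$ are $O(1)$. The phases $x_d$, $|x|$ and $x_d\pm|x|$ have no critical points on $\supp\varphi$, so
\[
\int uw_1w_2\,dx\gtrsim\rho^{d-3(d-1)/2}\sim\rho\|F_1\|_2\|F_2\|_2 .
\]

Let $\hat f_i(\lam\omega)=h(\lam)F_i(\omega)$, where $h\ge0$ is a bump function at $\lam=1$. Then
\[
\int_\R(ue^{-itH_0}f_1,e^{-itH_0}f_2)\,dt=C\int h(\lam)^2\lam^{2d-3}\int u(x)w_1(\lam x)w_2(\lam x)\,dx\,d\lam .
\]
If the bump is narrow enough, depending on $\rho$, this is $\gtrsim\rho\|f_1\|_2\|f_2\|_2$.

Take $f=e^{-iTH_0}f_1$ and $g=e^{-iTH_0}f_2$, and let $T\to+\infty$. The integral in the lemma tends to the integral just computed. By the explicit formula for $e^{-iTH_0}$, the product $\|f\|_p\|g\|_{p'}$ tends to a constant times
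\[
\|\hat f_1\|_p\|\hat f_2\|_{p'}\sim\rho^{-(d-1)\gamma}\|f_1\|_2\|f_2\|_2 .
\]
So any sufficiently large $T$ will do.

(ii) Let $M=\rho^\kappa$. The function
\[
\Phi(\xi)=\xi_1/\xi_d+(\xi_2^2+\dots+\xi_{d-1}^2)/\xi_d^2
\]
is even and homogeneous of degree $0$, and its Hessian at $e_d$ is non-singular. Fix a bump function $\varphi\ge0$ concentrated near $-\frac34e_d$, and fix $f$ such that $\hat f$ is a bump function concentrated near $e_d$. Put $u(x)=\varphi(x/\rho)\cos(M\Phi(x))$ and
\[
g=\rho^{-1}\int_{-\infty}^0u(2tD)f\,dt=h(D)\cos(M\Phi(D))f,\qquad h(\xi)=\int_{-\infty}^0\varphi(2t\xi)\,dt .
\]
Then $\|g\|_2\sim1$. Stationary phase gives $\|g\|_\infty\les M^{-d/2}$, and hence $\|g\|_{p'}\les M^{-d\gamma}$.

We have $e^{itH_0}ue^{-itH_0}=e^{-i|x|^2/4t}u(2tD)e^{i|x|^2/4t}$. For $\rho/10\le|t|\le10\rho$ we have $\||x|^2u(2tD)f\|_2\les M^2$, and therefore
\[
\|e^{itH_0}ue^{-itH_0}f-u(2tD)f\|_2\les M^2/\rho .
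\]
For the other $t$ we have $u(2tD)f=0$, while $\|ue^{-itH_0}f\|_2\les(\rho+|t|)^{-N}$ by non-stationary phase. The integral in the lemma thus equals $\rho\|g\|_2^2+O(M^2)$, and $M^2=o(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
The modulus of the integral in Lemma \ref{ex} is symmetric in $f$ and $g$. So the lemma holds also for $p>2$, with $f$ and $g$ exchanged. Put $\ep(\rho)=\rho^{1-\delta}M^{-s}$, which tends to $0$ as $\rho\to\infty$. The hypothesis allows us to choose $(M,L)$ so that
\[
\ep(\rho)L^\gamma\to\infty .
\]
We take the first pair if $(d-1)\gamma>\delta-1+s$, and otherwise the second pair with $\kappa$ close to $1/2$.

For a rapidly increasing sequence $\rho_n$, let $u_n,f_n,g_n,L_n$ be given by the lemma, and put
\[
\ep_n=\ep(\rho_n),\qquad U_n=\ep_n\rho_n^{-1}u_n,\qquad V=\sum_nU_n,\qquad V^n=\sum_{m\le n}U_m .
\]
Then $V\in S(\delta,s)\cap C^\infty$. We require that $\sum\ep_m\le\ep_0$ and $\sum_{m>n}\ep_m\le\ep_0\ep_n$ for all $n$, where $\ep_0$ is small.

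Write $W(V)$ for the wave operator of $H_0+V$, and consider the Born series of $\beta W(V)\chi$. The proof of Lemma \ref{L2} applies also with different radii on the two sides. Together with \eqref{free}, it shows that the term with the factors $U_{m_1},\dots,U_{m_r}$ has norm at most $C^r\ep_{m_1}\cdots\ep_{m_r}$ in $L^2$. For small $\ep_0$ the series converges, and
\[
\Big\|\beta\big(W(V)-W(V^{n-1})\big)\chi+i\beta\int_{-\infty}^0e^{itH_0}U_ne^{-itH_0}\chi\,dt\Big\|_{2\to2}\les\ep_0\ep_n .
\]
We pair this operator with $f_n$ and $g_n$. If $\ep_0$ is small enough, Lemma \ref{ex} gives a $c>0$, independent of $n$, such that
\[
\|\beta W(V)\chi\|_\pp+\|\beta W(V^{n-1})\chi\|_\pp\ge c\,\ep_nL_n^\gamma .
\]
Since $V^{n-1}\in C_0^\infty$, the second norm is finite by Theorem \ref{main}\,(1), and it does not depend on $\rho_n$. Choosing $\rho_n$ inductively, we can make the right side exceed this norm by at least $n$. Hence $W(V)\chi$ is unbounded in $L^p$. As $V$ is real, the same holds for $W_+$.
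\end{proof}

\end{document}
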